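\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wrk}{wrk}
\DeclareMathOperator{\trk}{trk}

\title[Ranks of elementary symmetric polynomials]{Ranks of elementary symmetric polynomials and permanents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the forms obtained by differentiating a monomial with a power of a general linear form. Adapting Dannetun's lifting of powers of linear forms to sets of points, we determine their Waring rank and their tensor rank when some variable of the monomial has exponent one. This gives the Waring rank of the elementary symmetric polynomials of even degree, which was left open by Lee, and the tensor rank of every rectangular permanent. In particular, the $n\times n$ permanent has tensor rank $2^{n-1}$. We also show that the tensor rank of any complex monomial equals its Waring rank. Finally, we prove that every minimal decomposition of a permanent with at least three rows is symmetric, and that in the square case it is Glynn's formula up to a scaling of the columns.
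\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be a field of characteristic $0$, and let $e_d\in k[X_1,\dots,X_n]$ be the elementary symmetric polynomial of degree $d\le n$. Its polarization is the permanent of a $d\times n$ matrix,
$$
\per_{d,n}(y)=\sum_{\sigma}y_{1,\sigma(1)}\cdots y_{d,\sigma(d)},
$$
where $\sigma$ runs over the injections $\{1,\dots,d\}\to\{1,\dots,n\}$. The Waring rank of $e_d$ is the least number of $d$-th powers of linear forms whose span contains $e_d$. The tensor rank of $\per_{d,n}$ is the least number of terms in an expression of it as a sum of products of $d$ linear forms, one in each row. These numbers have been studied in algebraic geometry and in complexity theory, see for example \cite{NW}, \cite{RS}, \cite{Lee}, \cite{GOV}, \cite{Pratt} and \cite{HJK}.

In this paper we determine both numbers for all $d$ and $n$. They coincide, and their common value is
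$$
\sum_{i=0}^{m}\binom ni \quad\text{if } d=2m+1,\qquad\quad
\sum_{i=0}^{m}\binom ni-\binom{n-1}{m-1}\quad\text{if } d=2m.
$$
This is a special case of Theorem \ref{thm: main}, which treats every form $\ell^s\circ M$, where $\ell$ is the sum of the partial derivatives and $M$ is a monomial in which some variable has exponent one.

As a consequence, the $n\times n$ permanent has tensor rank $2^{n-1}$. The remaining sections contain two further applications. We show that the tensor rank of a monomial over an algebraically closed field equals its Waring rank. We then prove that, for $d\ge3$, every minimal decomposition of $\per_{d,n}$ is symmetric and is supported on the vertices of a box.

\subsection{Background and motivation}
The Waring rank of $e_n=X_1\cdots X_n$ is $2^{n-1}$ by Ranestad and Schreyer \cite{RS}, and the Waring rank of all monomials was found in \cite{CCG}. Lee \cite{Lee} determined the Waring rank of $e_d$ for odd $d$. For $d=2m$ he showed that it lies between
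$$
\sum_{i=0}^m\binom ni-\binom{n-1}{m}\qquad\text{and}\qquad\sum_{i=0}^m\binom ni.
$$
To our knowledge the exact value has remained open. By our formula, neither bound is attained when $n>d$.

Much less was known about the tensor rank. Glynn's formula \cite{Glynn} expresses $\per_{n,n}$ with $2^{n-1}$ terms, while the method of partial derivatives \cite{NW} gives the lower bound $\binom{n}{\lfloor n/2\rfloor}$. The rank is $4$ for $n=3$ (see \cite{IT}), and Han, Ju and Kim \cite{HJK} proved that it is $8$ for $n=4$. Optimality of Glynn's formula is asserted in the preprint \cite{XG}, on the basis of an orbit argument, but the later paper \cite{HJK} treats $n\ge5$ as open. Our proof is independent of \cite{XG}.

Whether tensor rank and Waring rank agree is known as Comon's problem, and counterexamples have been given by Shitov \cite{Shitov}. Equality was proved for monomials in two variables in \cite{CCDJW}. Some intermediate, partially symmetric, ranks of monomials and elementary symmetric polynomials were computed in \cite{GOV}.

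Our decompositions come from a construction of Dannetun \cite{Dan}, which generalizes one of Diethorn et al.\ \cite{Diethorn}. In order to compute Betti numbers, he replaces each power of a linear form by a product of equally spaced linear forms which is congruent to it modulo $x_n^2$. Under a parity condition this lifts the apolar algebra of $\ell^s\circ M$ to a set of points. The condition says that $\ell^s\circ M$ has odd degree, and we reach the even degrees by changing the spacing. Similar grids were used for the real rank of monomials in \cite{CKOV} and \cite{HM}.

Our lower bound starts from the idea, used for Waring rank in \cite{RS} and \cite{CCG}, of multiplying by a non-zero divisor on the points of a decomposition. The new step is Lemma \ref{lemma: regular}, which makes this possible for decompositions that are not symmetric.

\section{Preliminaries}
Let $R=k[x_1,\dots,x_n]$ act on $S=k[X_1,\dots,X_n]$ by $x_i\circ F=\partial F/\partial X_i$. For a non-zero form $F\in S_d$, the apolar algebra $A_F=R/\Ann(F)$ is Artinian Gorenstein of socle degree $d$. Its Hilbert function satisfies $\HF_{A_F}(j)=\HF_{A_F}(d-j)$. For a form $f\in R$ we have
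\begin{equation}\label{eq: colon}
\Ann(f\circ F)=\Ann(F)\colon(f),\qquad\text{and so}\qquad fA_F\cong A_{f\circ F}(-\deg f).
\end{equation}
We identify a vector $v\in k^n$ with the linear form $\sum v_iX_i$, so that $y(v)=y\circ v$ for $y\in R_1$.

The \emph{Waring rank} $\wrk(F)$ is the least $r$ such that $F=\sum_{p=1}^r\lambda_pL_p^d$ with $\lambda_p\in k$ and $L_p\in S_1$. The \emph{tensor rank} $\trk(F)$ is the least $r$ for which there are non-zero $v_{p,i}\in S_1$ such that
\begin{equation}\label{eq: decomposition}
(y_1\cdots y_d)\circ F=\sum_{p=1}^r y_1(v_{p,1})\cdots y_d(v_{p,d})\qquad\text{for all }y_1,\dots,y_d\in R_1.
\end{equation}
Clearly $\trk(F)\le\wrk(F)$. For $F=e_d$, the left hand side of \eqref{eq: decomposition} is the permanent of the matrix with rows $y_1,\dots,y_d$. Thus $\trk(e_d)$ is the tensor rank of $\per_{d,n}$.

We will use the following two classical results.

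\begin{lemma}[Apolarity lemma, Lemma 1.15 in \cite{IK}]\label{lemma: apolarity}
Let $\mathbb X=\{L_1,\dots,L_r\}$ be a set of $k$-rational points of $\mathbb P^{n-1}$ with vanishing ideal $I_{\mathbb X}$. Then $F\in S_d$ lies in the span of $L_1^d,\dots,L_r^d$ if and only if $I_{\mathbb X}\subseteq\Ann(F)$.
\end{lemma}

\begin{theorem}[\cite{Stanley}, \cite{Watanabe}]\label{thm: SLP}
Let $J=(x_1^{a_1+1},\dots,x_n^{a_n+1})$, $N=a_1+\dots+a_n$ and $\ell=x_1+\dots+x_n$. For $0\le j\le N/2$, multiplication by $\ell^{N-2j}$ is a bijection $(R/J)_j\to(R/J)_{N-j}$.
\end{theorem}

With this notation, and for $0\le d\le N$ and $s=N-d$, we define
$$
F_{a,d}=\frac{1}{s!}\,\ell^s\circ(X_1^{a_1}\cdots X_n^{a_n})=\sum_{|\beta|=d}\binom{a_1}{\beta_1}\cdots\binom{a_n}{\beta_n}X^\beta.
$$
If all $a_i$ equal $1$ this is $e_d$, and if $d=N$ it is a monomial. After scaling the variables, $\ell$ may be replaced by any linear form with non-zero coefficients.

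\begin{lemma}\label{lemma: HF}
Let $F=F_{a,d}$. Then $\Ann(F)=J\colon(\ell^s)$, and $\HF_{A_F}(j)=\HF_{R/J}(j)$ for $j\le d/2$.
\end{lemma}
\begin{proof}
The first statement is \eqref{eq: colon}. If $0\le j\le d/2$ then $s\le N-2j$, so $\ell^s$ is injective on $(R/J)_j$ by Theorem \ref{thm: SLP}.
\end{proof}

\section{The ranks of $F_{a,d}$}
In this section $n\ge2$, the exponents $a_1,\dots,a_{n-1}$ are positive, and $a_n=1$, so that $x_n^2\in J$. We fix $1\le d\le N$ and put $s=N-d$ and $m=\lfloor d/2\rfloor$. We define integers $b_i$ and $\rho$ by
$$
\sum_i b_it^i=\prod_{i=1}^{n-1}(1+t+\dots+t^{a_i}),\qquad\quad
\rho=\sum_{i=0}^{m}b_i+\sum_{i=0}^{d-m-2}b_i.
$$
Note that $b_i=b_{N-1-i}$ and $\HF_{R/J}(i)=b_i+b_{i-1}$.

The goal is to prove that $\wrk(F_{a,d})\le\rho\le\trk(F_{a,d})$. For the first inequality we lift $J$ to the ideal of a grid, and we lift $\ell^s$ to a product of linear forms which vanishes on all but $\rho$ points of the grid. The variable $x_n$ is a non-zero divisor on these points. For the second inequality we show that an arbitrary decomposition has a substitute for this non-zero divisor, and that this forces it to have at least as many terms.

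We begin with the lifting. Let $c=1$ if $d$ is odd and $c=2$ if $d$ is even, so that $d+c=2m+2$, and set $z=x_n/c$. Define
$$
f_i=\prod_{j=0}^{a_i}\bigl(x_i-(a_i-2j)z\bigr)\quad\text{for } i<n,\qquad
f_n=\prod_{j=0}^{s-1}\bigl(\ell-(s-1-2j)z\bigr).
$$
In each product the coefficients of $z$ sum to zero. Hence
\begin{equation}\label{eq: congruence}
f_i\equiv x_i^{a_i+1}\quad\text{for } i<n,\qquad f_n\equiv\ell^s\pmod{x_n^2}.
\end{equation}
The common zeros of $f_1,\dots,f_{n-1}$ form a grid $\Gamma$, consisting of the points
$$
L_\alpha=\sum_{i=1}^{n-1}(a_i-2\alpha_i)X_i+cX_n,\qquad 0\le\alpha_i\le a_i.
$$
Let $\mathbb X\subseteq\Gamma$ be the set of points at which $f_n$ does not vanish.

\begin{remark}
For odd $d$ these are the polynomials of \cite[Section 3]{Dan}. For even $d$ the choice $c=1$ would give $\mathbb X=\Gamma$, because the values of $\ell$ on the grid would have the wrong parity. Taking $c=2$ corrects the parity and preserves \eqref{eq: congruence}.
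\end{remark}

\begin{lemma}\label{lemma: lifting}
We have $|\mathbb X|=\rho$ and $I_{\mathbb X}\subseteq\Ann(F_{a,d})$.
\end{lemma}
\begin{proof}
We have $z(L_\alpha)=1$ and $\ell(L_\alpha)=N-1+c-2|\alpha|=s+2m+1-2|\alpha|$. Therefore
\begin{equation}\label{eq: value}
f_n(L_\alpha)=\prod_{j=0}^{s-1}2(m+1-|\alpha|+j)=2^s\,s!\binom{m+s-|\alpha|}{s},
\end{equation}
where the binomial coefficient is read as a polynomial in its upper entry. This is non-zero exactly when $|\alpha|\le m$ or $|\alpha|\ge m+s+1$. The second condition is equivalent to $N-1-|\alpha|\le d-m-2$. There are $b_i=b_{N-1-i}$ vectors $\alpha$ with $|\alpha|=i$, so $|\mathbb X|=\rho$.

The ideal of $\Gamma$ is $J'=(f_1,\dots,f_{n-1})$. Indeed, modulo $J'$ every form is congruent to a form of degree at most $a_i$ in $x_i$ for all $i<n$, and such a form vanishes on $\Gamma$ only if it is zero. By \eqref{eq: congruence} we have $J'\subseteq J$ and $f_n-\ell^s\in J$. Using Lemma \ref{lemma: HF} we obtain
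$$
I_{\mathbb X}\subseteq J'\colon(f_n)\subseteq J\colon(f_n)=J\colon(\ell^s)=\Ann(F_{a,d}).\qedhere
$$
\end{proof}

By Lemma \ref{lemma: apolarity} this shows that $\wrk(F_{a,d})\le\rho$. The coefficients of the decomposition can also be written down.

\begin{prop}\label{prop: formula}
We have
$$
F_{a,d}=\frac{1}{2^{d-1}\,c\,d!}\sum_{\alpha}(-1)^{|\alpha|}\binom{m+s-|\alpha|}{s}\prod_{i=1}^{n-1}\binom{a_i}{\alpha_i}\;L_\alpha^d.
$$
\end{prop}
\begin{proof}
Let $Q$ be a polynomial of degree at most $N$ in $w=(w_1,\dots,w_n)$. We apply to $Q$ the $a_i$-th central difference with step $2$ in $w_i$, for each $i<n$, and the first central difference with step $2c$ in $w_n$. Since the total order is $N$, this gives
$$
\sum_{\alpha}\sum_{\epsilon=\pm1}(-1)^{|\alpha|}\epsilon\prod_{i<n}\binom{a_i}{\alpha_i}\,Q(a_1-2\alpha_1,\dots,a_{n-1}-2\alpha_{n-1},\epsilon c)=2^Nc\,\partial_w^aQ.
$$
Now take
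$$
Q(w)=(w_1X_1+\dots+w_nX_n)^d\prod_{j=0}^{s-1}\bigl(w_1+\dots+w_n-(s-1-2j)\bigr).
$$
Only the part of degree $N$ contributes to the derivative, and $\partial_w^aQ=s!\,d!\,F_{a,d}$. Moreover $Q(-w)=(-1)^NQ(w)$, so the terms with $\epsilon=1$ and those with $\epsilon=-1$ have the same sum. A term with $\epsilon=1$ contains the value $f_n(L_\alpha)L_\alpha^d$ of $Q$, and the formula follows from \eqref{eq: value}.
\end{proof}

We turn to the lower bound. Until Proposition \ref{prop: lower} we let $F\in S_d$ be any non-zero form, we put $A=A_F$, and we fix a decomposition \eqref{eq: decomposition} with $r$ terms.

Consider $k^r$ as a ring under coordinatewise multiplication, and let $\tr\colon k^r\to k$ be the sum of the coordinates. For $y\in R_1$ and $1\le i\le d$ we write
$$
y^{(i)}=\bigl(y(v_{1,i}),\dots,y(v_{r,i})\bigr)\in k^r.
$$
Then \eqref{eq: decomposition} says that $\tr(y_1^{(1)}\cdots y_d^{(d)})=(y_1\cdots y_d)\circ F$. For $P\subseteq\{1,\dots,d\}$, let $V_P\subseteq k^r$ be the span of all products $\prod_{i\in P}y_i^{(i)}$ with $y_i\in R_1$. In particular $V_\emptyset$ consists of the constant vectors. We write $P^c$ for the complement of $P$.

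\begin{lemma}\label{lemma: projection}
There is a linear surjection $\pi_P\colon V_P\to A_{|P|}$ which sends $\prod_{i\in P}y_i^{(i)}$ to $\prod_{i\in P}y_i$. Its kernel $K_P$ satisfies
$$
r\ge\HF_A(|P|)+\dim K_P+\dim K_{P^c}.
$$
\end{lemma}
\begin{proof}
Suppose that a linear combination of products $\prod_{i\in P}y_i^{(i)}$ is zero in $k^r$, and let $f\in R_{|P|}$ be the same combination of the products $\prod_{i\in P}y_i$. Multiplying by any $\prod_{i\notin P}y_i^{(i)}$ and taking the trace, we find that $f\circ F$ is annihilated by every form of degree $d-|P|$. Hence $f\circ F=0$. So $\pi_P$ is well defined, and it is surjective because $A$ is generated in degree one.

For $u\in V_P$ and $u'\in V_{P^c}$ we have $\tr(uu')=(\pi_P(u)\pi_{P^c}(u'))\circ F$. Thus $K_{P^c}$ is orthogonal to $V_P$ under the non-degenerate form $\tr(uu')$ on $k^r$. This gives $r\ge\dim V_P+\dim K_{P^c}$, which is the stated inequality.
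\end{proof}

If $P$ and $Q$ are disjoint, $u\in V_P$ and $u'\in V_Q$, then $uu'\in V_{P\cup Q}$ and
$$
\pi_{P\cup Q}(uu')=\pi_P(u)\pi_Q(u').
$$
Now fix a linear form $x\in R_1$, and set
$$
U_P=\sum_{i\in P}x^{(i)}V_{P\setminus\{i\}}\subseteq V_P.
$$
Then $U_\emptyset=0$ and $\pi_P(U_P)=(xA)_{|P|}$. If the decomposition is symmetric, multiplication by $x^{(j)}$ is injective on $U_P$. In general it is not, since the vectors $x^{(i)}$ may vanish at different coordinates. The next lemma corrects this with the help of the elements $x^{(i)}y^{(j)}-y^{(i)}x^{(j)}$, which map to zero in $A$.

\begin{lemma}\label{lemma: regular}
Let $j\notin P$ and $Q=P\cup\{j\}$. There is an injective linear map $\phi\colon U_P\to U_Q$ such that $\pi_Q(\phi(U_P))\subseteq x^2A$.
\end{lemma}
\begin{proof}
Since $k$ is infinite and the $v_{p,j}$ are non-zero, we can choose $y\in R_1$ such that no coordinate of $y^{(j)}$ is zero. Choose a basis of $U_P$ consisting of elements of the form $x^{(i)}w$, with $i\in P$ and $w\in V_{P\setminus\{i\}}$, and fix one such expression for each basis element. Let $\psi\colon U_P\to V_P$ be the linear map which sends the basis element $x^{(i)}w$ to $y^{(i)}w$. Then
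$$
x\,\pi_P(\psi(u))=y\,\pi_P(u)
$$
holds on the basis, and hence for all $u\in U_P$. For $\lambda\in k$ define
$$
\phi_\lambda(u)=\bigl(y^{(j)}+\lambda x^{(j)}\bigr)u-x^{(j)}\psi(u).
$$
Both $y^{(j)}U_P$ and $x^{(j)}V_P$ are contained in $U_Q$, so $\phi_\lambda$ maps $U_P$ to $U_Q$. Furthermore,
$$
\pi_Q(\phi_\lambda(u))=(y+\lambda x)\pi_P(u)-x\,\pi_P(\psi(u))=\lambda x\,\pi_P(u)\in x^2A.
$$

It remains to find a $\lambda$ for which $\phi_\lambda$ is injective. Extend $\psi$ to an endomorphism of $k^r$. The same formula then defines $\phi_\lambda$ on all of $k^r$, and we consider its matrix. Let $\xi_p$ and $\eta_p$ be the coordinates of $x^{(j)}$ and $y^{(j)}$. If $\xi_p=0$, then row $p$ is $\eta_p$ times the $p$-th unit vector. If $\xi_p\ne0$, then row $p$ is $\lambda\xi_p$ times the $p$-th unit vector, plus a row which does not depend on $\lambda$. Therefore $\det\phi_\lambda$ is a polynomial in $\lambda$ with leading coefficient
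$$
\prod_{\xi_p\ne0}\xi_p\prod_{\xi_p=0}\eta_p\ne0.
$$
So $\phi_\lambda$ is injective for all but finitely many $\lambda$.
\end{proof}

\begin{prop}\label{prop: lower}
Let $F\in S_d$ be non-zero, let $A=A_F$ and let $x\in R_1$.
\begin{enumerate}
\item We have $\trk(F)\ge\dim_k(xA/x^2A)$.
\item If $x^2\circ F=0$, then for every $0\le j\le d$ we have
$$
\trk(F)\ge\HF_A(j)+\sum_{i<j}\HF_{xA}(i)+\sum_{i<d-j}\HF_{xA}(i).
$$
\end{enumerate}
\end{prop}
\begin{proof}
In the situation of Lemma \ref{lemma: regular}, the map $U_Q\to(xA/x^2A)_{|Q|}$ induced by $\pi_Q$ is surjective, and its kernel contains a copy of $U_P$. By induction on $|P|$ it follows that
\begin{equation}\label{eq: growth}
\dim U_P\ge\sum_{i\le|P|}\HF_{xA/x^2A}(i)
\end{equation}
for every $P$. Taking $P=\{1,\dots,d\}$ and using $r\ge\dim U_P$ gives (1).

Now suppose that $x^2A=0$. Then the map of Lemma \ref{lemma: regular} embeds $U_P$ in $K_Q$. So \eqref{eq: growth} gives
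$$
\dim K_Q\ge\sum_{i<|Q|}\HF_{xA}(i)
$$
for every non-empty $Q$, and this is trivially true for $Q=\emptyset$. Applying it to a set of size $j$ and to its complement, we obtain (2) from Lemma \ref{lemma: projection}.
\end{proof}

The two bounds meet, and this is our main result.

\begin{theorem}\label{thm: main}
Let $k$ be any field of characteristic $0$, let $a=(a_1,\dots,a_{n-1},1)$ and let $1\le d\le|a|$. With $m=\lfloor d/2\rfloor$ and $\sum_ib_it^i=\prod_{i<n}(1+t+\dots+t^{a_i})$ we have
$$
\trk(F_{a,d})=\wrk(F_{a,d})=\sum_{i=0}^{m}b_i+\sum_{i=0}^{d-m-2}b_i.
$$
A minimal decomposition is given by Proposition \ref{prop: formula}.
\end{theorem}
\begin{proof}
Let $F=F_{a,d}$ and $A=A_F$. By Lemmas \ref{lemma: apolarity} and \ref{lemma: lifting} we have $\trk(F)\le\wrk(F)\le\rho$.

For the other inequality we apply Proposition \ref{prop: lower}(2) with $x=x_n$ and $j=m$. Lemma \ref{lemma: HF} gives $\HF_A(m)=b_m+b_{m-1}$. The derivative $x_n\circ F$ is the form $F_{\overline a,d-1}$ in $X_1,\dots,X_{n-1}$, where $\overline a=(a_1,\dots,a_{n-1})$. So by \eqref{eq: colon}, and Lemma \ref{lemma: HF} in $n-1$ variables,
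$$
\HF_{x_nA}(i+1)=b_i\qquad\text{for } i\le\frac{d-1}{2}.
$$
Both $m-2$ and $d-m-2$ lie in this range. We conclude that
$$
\trk(F)\ge b_m+b_{m-1}+\sum_{i=0}^{m-2}b_i+\sum_{i=0}^{d-m-2}b_i=\rho.\qedhere
$$
\end{proof}

\begin{corollary}\label{cor: elementary}
Let $1\le d\le n$. The Waring rank of $e_d$ and the tensor rank of $\per_{d,n}$ are both equal to
$$
\sum_{i=0}^{m}\binom ni \quad\text{if } d=2m+1,\qquad\quad
\sum_{i=0}^{m}\binom ni-\binom{n-1}{m-1}\quad\text{if } d=2m.
$$
In particular, $\per_{n,n}$ has tensor rank $2^{n-1}$.
\end{corollary}
\begin{proof}
The case $n=1$ is trivial. Otherwise we take all $a_i=1$, so that $b_i=\binom{n-1}{i}$, and use $\binom{n-1}{i}+\binom{n-1}{i-1}=\binom ni$. For $d=n$ we have $s=0$, so $\mathbb X$ is the whole grid, which has $2^{n-1}$ points.
\end{proof}

\begin{example}
The rank of $e_4$ is $\binom n2+2$. The table compares it with Lee's bounds and with the bound $\binom n2$ coming from partial derivatives.
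$$
\begin{matrix}
n: & 5 & 6 & 7 & 8\\
\text{Lee's lower bound:} & 10 & 12 & 14 & 16\\
\text{partial derivatives:} & 10 & 15 & 21 & 28\\
\text{rank:} & 12 & 17 & 23 & 30\\
\text{Lee's upper bound:} & 16 & 22 & 29 & 37
\end{matrix}
$$
For $n=5$ and $I\subseteq\{1,2,3,4\}$, let $L_I$ be obtained from $X_1+X_2+X_3+X_4+2X_5$ by changing the signs of the $X_i$ with $i\in I$. Proposition \ref{prop: formula} gives the minimal decomposition
$$
384\,e_4=3L_\emptyset^4-2\sum_{|I|=1}L_I^4+\sum_{|I|=2}L_I^4-L_{\{1,2,3,4\}}^4.
$$
\end{example}

\begin{remark}
The proof of Proposition \ref{prop: lower} applies to any symmetric multilinear form over an infinite field, if the map $f\mapsto f\circ F$ is replaced by the corresponding linear functional on $R_d$. For $\per_{n,n}$ this functional is the coefficient of $x_1\cdots x_n$, and $A=R/(x_1^2,\dots,x_n^2)$ in every characteristic. Tensor rank cannot increase under a field extension, so $\per_{n,n}$ has rank at least $2^{n-1}$ over every field. By Glynn's formula, equality holds whenever the characteristic is not $2$.
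\end{remark}

Our lower bounds do not pass to limits, and we make no claim about border ranks. They also do not cover expressions for the permanent in which a linear factor involves several rows.

\section{The tensor rank of monomials}
In this short section we drop the assumption that some exponent equals one. Part (1) of Proposition \ref{prop: lower} is known with $\wrk$ in place of $\trk$. It is implicit in \cite{CCG} and is stated in \cite{DT}. It now follows that Comon's problem has a positive answer for every form whose Waring rank attains that bound. The main example is the following.

\begin{theorem}\label{thm: monomial}
Let $k$ be algebraically closed and let $M=X_1^{a_1}\cdots X_n^{a_n}$, where $a_1\ge\dots\ge a_n\ge1$. Then
$$
\trk(M)=\wrk(M)=\prod_{i=1}^{n-1}(a_i+1).
$$
\end{theorem}
\begin{proof}
The second equality is the theorem of Carlini, Catalisano and Geramita \cite{CCG}. We have $A=A_M=R/(x_1^{a_1+1},\dots,x_n^{a_n+1})$. Since $a_n\ge1$, the quotient $x_nA/x_n^2A$ has a basis consisting of the monomials $x_1^{\beta_1}\cdots x_{n-1}^{\beta_{n-1}}x_n$ with $\beta_i\le a_i$. Proposition \ref{prop: lower}(1) therefore gives $\trk(M)\ge\prod_{i<n}(a_i+1)$.
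\end{proof}

The partially symmetric ranks studied in \cite{GOV} lie between the tensor rank and the Waring rank. Hence Theorems \ref{thm: main} and \ref{thm: monomial} determine all of them for the forms in question.

\section{Minimal decompositions of permanents}
For $F=e_d$, the points used in Proposition \ref{prop: formula} are vertices of a box. We finish by showing that this is forced, even among decompositions which are not assumed to be symmetric. The result fails for $d=2$, where the permanent is a non-degenerate bilinear form.

\begin{theorem}\label{thm: structure}
Let $3\le d\le n$, and let \eqref{eq: decomposition} be a decomposition of $F=e_d$ with $r=\trk(e_d)$ terms. Then there are non-zero $\gamma_1,\dots,\gamma_{n-1}\in k$ such that, for each $p$, the vectors $v_{p,1},\dots,v_{p,d}$ are all proportional to one linear form
$$
L_p=\pm\gamma_1X_1\pm\dots\pm\gamma_{n-1}X_{n-1}+X_n.
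$$
If $d=n$, the decomposition is
$$
\per_{n,n}(y)=\frac{1}{2^{n-1}\gamma_1\cdots\gamma_{n-1}}\sum_{\epsilon\in\{\pm1\}^{n-1}}\epsilon_1\cdots\epsilon_{n-1}\prod_{i=1}^n\Bigl(\sum_{\mu<n}\epsilon_\mu\gamma_\mu y_{i,\mu}+y_{i,n}\Bigr),
$$
which is Glynn's formula with scaled columns.
\end{theorem}
\begin{proof}
We use the notation of Lemma \ref{lemma: projection} and write $h_j=\HF_A(j)$. By Lemma \ref{lemma: HF} and symmetry, $h_j=h_{d-j}=\binom nj$ for $j\le d/2$. Since $\sum_{i\le j}\binom{n-1}{i}=\binom nj+\binom n{j-2}+\cdots$, Theorem \ref{thm: main} can be written as
\begin{equation}\label{eq: parity}
r=\sum_{j\equiv m\ (\mathrm{mod}\ 2)}h_j.
\end{equation}
As $h_1=n$, each map $y\mapsto y^{(i)}$ is an isomorphism $R_1\to V_{\{i\}}$. Equivalently, $v_{1,i},\dots,v_{r,i}$ span $S_1$.

For $i\ne j$ the space $K_{\{i,j\}}$ contains the elements
\begin{equation}\label{eq: quadrics}
x_\mu^{(i)}x_\nu^{(j)}-x_\nu^{(i)}x_\mu^{(j)}\qquad\text{and}\qquad x_\mu^{(i)}x_\mu^{(j)},\qquad 1\le\mu,\nu\le n.
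\end{equation}
These do not all vanish at any coordinate $p$. Indeed, if those of the first kind vanish then $v_{p,i}$ and $v_{p,j}$ are proportional, and if those of the second kind also vanish then $v_{p,i}=0$. Hence $K_{\{i,j\}}$ contains a unit $q$ of $k^r$. If $P$ is disjoint from $\{i,j\}$, then $qV_P\subseteq K_{P\cup\{i,j\}}$, and so
$$
\dim V_{P\cup\{i,j\}}\ge h_{|P|+2}+\dim V_P.
$$
Adding pairs of indices for as long as possible, we get for every $P$ that
\begin{equation}\label{eq: chain}
r\ge\dim K_P+h_{|P|}+h_{|P|+2}+h_{|P|+4}+\cdots.
\end{equation}

We claim that $K_{\{i,j\}}=kq$. Suppose first that $m$ is even or that $d$ is odd. Then \eqref{eq: parity} equals the sum of the $h_j$ with $j$ even, where for odd $d$ we use $h_j=h_{d-j}$. So \eqref{eq: chain} gives $\dim K_{\{i,j\}}\le h_0=1$.

In the remaining case $d=2m$ with $m$ odd, so $d\ge6$. For any $l\notin\{i,j\}$, \eqref{eq: parity} and \eqref{eq: chain} give $\dim K_{\{i,j,l\}}\le h_1=n$. This space contains $K_{\{i,j\}}V_{\{l\}}$, and its subspace $qV_{\{l\}}$ already has dimension $n$. Therefore every $\theta\in q^{-1}K_{\{i,j\}}$ satisfies $\theta V_{\{l\}}\subseteq V_{\{l\}}$. Fix such a $\theta$ and two distinct indices $l,l'\notin\{i,j\}$. There are endomorphisms $\Theta,\Theta'$ of $R_1$ with
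$$
\theta y^{(l)}=(\Theta y)^{(l)}\qquad\text{and}\qquad\theta y^{(l')}=(\Theta'y)^{(l')}.
$$
Applying $\pi_{\{l,l'\}}$ to $\theta x_\mu^{(l)}x_\nu^{(l')}$ shows that $(\Theta x_\mu)x_\nu=x_\mu(\Theta'x_\nu)$ in $A_2$. The square-free monomials form a basis of $A_2$. For distinct $\mu,\nu,\kappa$, comparing coefficients of $x_\kappa x_\nu$ shows that $x_\kappa$ does not occur in $\Theta x_\mu$. So $\Theta$ is diagonal, and likewise $\Theta'$. The coefficient of $x_\mu x_\nu$ gives $\Theta_{\mu\mu}=\Theta'_{\nu\nu}$ for all $\mu\ne\nu$, and as $n\ge3$ it follows that $\Theta$ is a scalar. Since no $v_{p,l}$ is zero, $\theta$ is a constant vector. This proves the claim.

By the claim, all the elements \eqref{eq: quadrics} are scalar multiples of $q=(q_1,\dots,q_r)$. In other words, there are $\omega\in\bigwedge^2S_1$ and $\zeta_1,\dots,\zeta_n\in k$, independent of $p$, such that
$$
v_{p,i}\wedge v_{p,j}=q_p\,\omega\qquad\text{and}\qquad x_\mu(v_{p,i})\,x_\mu(v_{p,j})=q_p\,\zeta_\mu.
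$$
If $\omega\ne0$, then all the $v_{p,i}$ lie in the two-dimensional subspace determined by $\omega$. This is impossible, since they span $S_1$. Hence $\omega=0$. As $i$ and $j$ were arbitrary, $v_{p,1},\dots,v_{p,d}$ are multiples of a single form $L_p$.

The second equation now says that the vector $(x_\mu(L_p)^2)_\mu$ is a non-zero multiple of $(\zeta_\mu)_\mu$ for every $p$. No $\zeta_\mu$ is zero, because the $L_p$ span $S_1$. We may therefore normalize so that $x_n(L_p)=1$, and then $x_\mu(L_p)^2=\zeta_\mu/\zeta_n$ for all $p$. The first statement follows with $\gamma_\mu=x_\mu(L_1)$.

Lastly, let $d=n$. By minimality the forms $L_p^n$ are linearly independent. There are $2^{n-1}$ of them, so every choice of signs occurs, and their coefficients in $e_n$ are uniquely determined. Glynn's formula with scaled columns uses the same linear forms, and hence it is the given decomposition.
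\end{proof}

\end{document}
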